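# Rigidity and finiteness for ℚ-homology planes and rational cuspidal curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a non-trivial family of smooth ℚ-homology planes of log general type. This disproves the Rigidity Conjecture of Flenner and Zaidenberg. We also disprove Palka's Negativity Conjecture and the conjectures of tom Dieck–Petrie and Koras for ℚ-homology planes. In contrast, we prove that every rational cuspidal plane curve with complement of log general type is projectively rigid. Finally, we prove the Finiteness Conjecture for the boundaries of ℚ-homology planes, including singular ones.

## 1. Introduction

We work over ℂ. A *ℚ-homology plane* is a normal surface $S$ with $H_i(S,\mathbb Q)=0$ for $i>0$. Those whose smooth locus is not of log general type are classified (see [Pa2]). In the remaining case no general structure theorem was known, only restrictions such as the theorem of Palka and Koras [PK] that $S$ cannot have negative Kodaira dimension.

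Let $S$ be a smooth ℚ-homology plane of log general type, and let $(X,D)$ be its minimal simple normal crossing (snc) completion. Put $K=K_X$ and $\Theta=T_X(-\log D)$. The subject is organized around five conjectures, which we state as in [Pe, Conjectures 1.1, 1.2].

1. **Rigidity** (Flenner–Zaidenberg [FZ1, Za2]). $S$ is rigid and unobstructed: $H^1(\Theta)=H^2(\Theta)=0$. The weak form asserts that $\chi(\Theta)=0$.
2. **Negativity** (Palka [Pa1]). $\kappa(K+\frac12D)=-\infty$.
3. **Lines and conics** (tom Dieck–Petrie). Some birational morphism $X\to\mathbb P^2$ maps $D$ to a union of lines and conics.
4. **Automorphisms** (Koras). $|\operatorname{Aut}S|\le6$.
5. **Finiteness.** Only finitely many core graphs of $D$ occur. The *core graph* is the unweighted dual graph with each maximal twig collapsed to a vertex.

The most studied case is $S=\mathbb P^2\setminus C$, where $C$ is a rational cuspidal curve, that is, a curve homeomorphic to $\mathbb P^1$. Here $S$ is of log general type whenever $C$ has at least three cusps [Wak]. The projective rigidity of such curves is the first assertion of "Rigidity Conjecture II" in [Za2].

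**Previous results.** Rigidity was verified for many explicit surfaces [FZ1], and for curves of degree $d$ with at least three cusps and a cusp of multiplicity at least $d-3$ [FZ2, FZ3]. Palka–Pełka [PP] and Pełka [Pe] classified the curves and the surfaces that satisfy (2), and showed that (2) implies the other four conjectures. Tono [To] bounded the number of twigs, which gives Zaidenberg's original, weaker form of (5). Palka [Pa1] proved (5) for complements of cuspidal curves.

We decide all five conjectures, and we prove projective rigidity unconditionally.

**Theorem A.** *Conjectures (1)–(4) are false. Among smooth ℚ-homology planes of log general type there are:*

- *(a) a one-parameter family with uncountably many isomorphism classes, whose members have $h^1(\Theta)=h^2(\Theta)\geq1$;*
- *(b) a surface with $\chi(\Theta)=h^0(2K+D)=1$, for which no birational map $X\dashrightarrow\mathbb P^2$ takes $D$ into a union of lines and conics;*
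- *(c) a surface with $\chi(\Theta)=2$, $\kappa(K+\frac12D)=2$ and $|\operatorname{Aut}S|\geq24$.*

**Theorem B.** *Let $C\subset\mathbb P^2$ be a rational cuspidal curve whose complement is of log general type, for example one with at least three cusps. Then $H^1(\Theta)=0$. Hence $C$ is projectively rigid: its small equisingular deformations are projectively equivalent to it. Up to projective equivalence there are finitely many such curves of each degree, and each is defined over a number field.*

An *expansion* of an snc pair $(X_0,D_0)$ is defined as follows [Pe]. Choose some nodes of $D_0$. Over each of them blow up nodes repeatedly, producing a chain with a unique $(-1)$-curve. The new boundary is the reduced total transform of $D_0$ minus these $(-1)$-curves.

**Theorem C.** *There is a bounded family of snc pairs such that every smooth ℚ-homology plane of log general type is the complement of the boundary in an expansion of one of them. Conjecture (5) is true. More generally, for all ℚ-homology planes with smooth locus of log general type, the minimal boundaries at infinity have finitely many core graphs, and $|\operatorname{Aut}S|$ is bounded by an absolute constant.*

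Two questions remain open. Our counterexamples have $H_1(S,\mathbb Z)\neq0$, so they do not decide (1)–(4) for ℤ-homology planes; for these we give a rigidity criterion in Corollary 4.2. For cuspidal curves we do not prove $H^2(\Theta)=0$, although Theorem B reduces it to the numerical equality $K\cdot(K+D)=0$.

The proof of Theorem B uses a flat logarithmic connection on the canonical bundle. A related comparison, between Jacobian modules and Milnor fibre cohomology, is due to Walther [Wal]. It was used in [DS, Zh] to prove that rational cuspidal curves are free or nearly free.

## 2. Preliminaries

Write $\Omega=\Omega^1_X(\log D)$, and let $e$ denote the topological Euler characteristic. Let $\beta_i$ be the number of neighbours of a component $D_i$ of $D$. The component is a *tip* if $\beta_i=1$ and is *branching* if $\beta_i\geq3$. A *twig* is a chain of non-branching components starting at a tip. We use the following known facts.

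**(P1)** A smooth ℚ-homology plane is affine [Fu] and rational [GP]. So $D$ supports an ample divisor. Moreover, $D$ is a tree of smooth rational curves whose classes form a basis of $\operatorname{Pic}X\otimes\mathbb Q$. Conversely, by Lefschetz duality, the complement of such a tree in a rational surface is a ℚ-homology plane.

**(P2)** A ℚ-homology plane with smooth locus $S_0$ of log general type is affine and contains no curve homeomorphic to $\mathbb C$. The log canonical divisor of an snc completion of $S_0$ has volume at most $3$, by the logarithmic Bogomolov–Miyaoka–Yau inequality. See [Za1, MT, GM] and [PK, 2.15, 3.1].

**(P3)** Let $S$ be smooth of log general type and let $(X,D)$ be minimal. The components of each maximal twig $U_1+\dots+U_n$, with tip $U_1$, have self-intersection at most $-2$. Let $U_j^*$ be the ℚ-divisor supported on this twig with $U_j^*\cdot U_i=-\delta_{ij}$. Let $N$ be the sum of the divisors $U_1^*$ over all maximal twigs. Then $N\geq0$, $\lfloor N\rfloor=0$, and $P=K+D-N$ is nef and big. This follows from (P2) and the theory of peeling [Fu, §6], [Mi, §2.3].

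For $i\le j$, Cramer's rule gives
$$-U_i^*\cdot U_j^*=\frac{\operatorname{disc}(U_1+\dots+U_{i-1})\operatorname{disc}(U_{j+1}+\dots+U_n)}{\operatorname{disc}(U_1+\dots+U_n)}>0,$$
where disc is the determinant of minus the intersection matrix. In particular,
$$-(U_j^*)^2\geq-U_j^*\cdot N.\tag{2.1}$$

**(P4)** For a surjective morphism from a smooth affine surface to a smooth curve with irreducible general fibre, every fibre has Euler characteristic at least that of the general fibre [Su, Za1].

The next lemma is also known [FZ1, Pa1].

**Lemma 2.1.** *In the situation of (P3), write $K\equiv\sum k_iD_i$. Then $H^0(\Theta)=0$ and*
$$\chi(\Theta)=h^0(2K+D)=K\cdot(K+D)=\sum k_i(\beta_i-2).$$

*Proof.* The group $\operatorname{Aut}S$ is finite, so $H^0(\Theta)=0$. Riemann–Roch gives
$$\chi(K)-\chi(\Omega(K))+\chi(2K+D)=c_2(\Omega)=e(S)=1.$$
Since $\chi(K)=1$, Serre duality gives $\chi(\Theta)=\chi(2K+D)$. This equals $K\cdot(K+D)$, because $D\cdot(K+D)=-2$. The higher cohomology of $2K+D=K+\lceil P\rceil$ vanishes by Kawamata–Viehweg. The last equality is adjunction. ∎

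## 3. Proof of Theorem A

In each example we find $K\equiv\sum k_iD_i$ with all $k_i>-1$. Since $D$ supports an ample divisor, $K+D$ is then big. In each example all $(-1)$-curves of $D$ are branching, so the completion is minimal.

### (a) A family with moduli

Let $\mathcal E$ be an elliptic curve and $\tau\in\mathcal E$ a point of order $2$. Let $G=(\mathbb Z/2)^2$ act on $\mathcal E\times\mathbb P^1$ by
$$\sigma_1(w,z)=(-w,-z),\qquad\sigma_2(w,z)=(\tau-w,1/z).$$
The element $\sigma_1\sigma_2$ has no fixed points. The quotient has eight singular points, all of type $A_1$. Four are the images of $(w,0)$ with $2w=0$, and four are the images of $(w,1)$ with $2w=\tau$.

Let $Y$ be the minimal resolution, with corresponding $(-2)$-curves $T_1,\dots,T_4$ and $T_5,\dots,T_8$. It is ruled over $\mathcal E/G\cong\mathbb P^1$, so it is rational. Its Picard rank is $10$.

Let $B_1,B_2,H$ be the strict transforms of the images of $\mathcal E\times\{0\}$, $\mathcal E\times\{1\}$ and $\{0\}\times\mathbb P^1$. They are smooth rational curves with $B_i^2=-2$ and $H^2=-1$. The divisors
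$$F_1=2B_1+T_1+\dots+T_4,\qquad F_2=2B_2+T_5+\dots+T_8$$
are fibres of $Y\to\mathbb P^1/G$. The quotient map is étale in codimension one and the resolution is crepant, so $K_Y\equiv-\frac12F_2$.

The curve $\{0\}\times\mathbb P^1$ passes through $(0,0)$ and through $(0,\infty)=\sigma_2(\tau,0)$. So $H$ meets two of $T_1,\dots,T_4$, say $T_1$ and $T_2$. It also meets $B_2$ once. The eleven curves $B_1,B_2,H,T_i$ span $\operatorname{Pic}Y\otimes\mathbb Q$. They form a connected snc divisor whose only cycle is $H,T_1,B_1,T_2$.

Let $X\to Y$ be the blow-up of $B_1\cap T_1$, with exceptional curve $A$. Let $D$ be the strict transform of the eleven curves. It is a tree. If $F_1'$ is the strict transform of $F_1$, then $F_1'+3A\equiv F_2$. Hence the eleven components of $D$ span $\operatorname{Pic}X\otimes\mathbb Q$, which has rank $11$. By (P1), $S=X\setminus D$ is a ℚ-homology plane. Moreover,
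$$K\equiv-\tfrac12F_2+A\equiv-\tfrac13F_1'-\tfrac16F_2.$$
So $S$ is of log general type, and Lemma 2.1 gives $\chi(\Theta)=0$.

The minimal completion of $S$ is unique [Pe, §2], and $B_2$ is the only component of $D$ with five neighbours. The four points where it meets tips are the branch points of the double cover $\mathcal E\to B_2$. Thus $S$ determines $j(\mathcal E)$.

The construction works in families of pairs $(\mathcal E,\tau)$. So every member has non-trivial deformations, and $h^2(\Theta)=h^1(\Theta)\geq1$.

### (b) Two nodal cubics

Consider the rational elliptic surface $y^2=x^3-3x+t$. It has irreducible nodal fibres at $t=\pm2$ and a fibre of type $II^*$ at infinity. Let $X$ be its blow-up at the two nodes, with exceptional curves $A_\pm$. Let $C_\pm$ be the strict transforms of the nodal fibres.

Let $D$ consist of $C_+$, $C_-$, the zero section and the nine components of the $II^*$ fibre. It is a tree of smooth rational curves. The last ten curves form a basis of the Picard group of the elliptic surface, and $C_\pm\sim F-2A_\pm$ for a fibre $F$. So $X\setminus D$ is a ℚ-homology plane. From $K\sim-F+A_++A_-$ we get
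$$2K+C_++C_-\sim0.$$
Hence $K+D$ is big, and $h^0(2K+D)=\chi(\Theta)=1$ by Lemma 2.1.

Given a birational map $X\dashrightarrow\mathbb P^2$, resolve it by $X'\to X$. The curve $C_++C_-$ is smooth, so its strict transform $C'$ satisfies $|2K_{X'}+C'|\neq\emptyset$. Pushing forward to $\mathbb P^2$, we see that the image of $C'$ has degree at least $6$. So one of $C_\pm$ maps to a curve of degree at least $3$.

### (c) The dual Hesse arrangement

The nine lines $(x^3-y^3)(y^3-z^3)(z^3-x^3)=0$ meet only in twelve triple points, four on each line. (This arrangement also yields an exceptional singular ℚ-homology plane of Kodaira dimension zero [Pa2].) Let $X$ be the blow-up of the twelve points. The lines become disjoint $(-3)$-curves $L_0,\dots,L_8$, and $3K+\sum L_i\sim0$.

Let $E_1,\dots,E_4$ be the exceptional curves meeting $L_0$, and put $D=\sum L_i+\sum E_j$. Each $E_j$ joins $L_0$ to two of the other eight lines. So $D$ is a tree with $13$ components, and $13$ is the Picard rank of $X$.

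Diagonalize the intersection form, starting from the tips. This gives eight entries $-3$, four entries $-1+\frac23=-\frac13$, and one entry $-3+4\cdot3=9$. The form is nondegenerate, so $X\setminus D$ is a ℚ-homology plane.

The divisor $K+\frac12D\equiv\frac16\sum L_i+\frac12\sum E_j$ is big, and Lemma 2.1 gives $\chi(\Theta)=2$. The Hessian group, of order $216$, permutes the nine lines transitively. The stabilizer of $L_0$ has order $24$ and acts faithfully on $X\setminus D$. ∎

## 4. A connection on the canonical bundle

Let $(X,D)$ be as in (P3), and write
$$K\equiv\Delta=\sum k_iD_i,\qquad k_i\in\mathbb Q.$$
Let $m$ be the order of $K$ in $\operatorname{Pic}S$. There is a rational $m$-canonical form with divisor $m\Delta$. Its $m$-th root $\omega$ is a multivalued nowhere vanishing $2$-form on $S$.

Declaring $\omega$ to be flat defines an integrable logarithmic connection on $\mathcal O(K)$, with residue $-k_i$ along $D_i$. We obtain a linear map
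$$\nabla:H^0(\Omega(K))\longrightarrow H^0(2K+D),\qquad\nabla\eta=d(\eta/\omega)\otimes\omega.$$

**Proposition 4.1.** $h^1(\Theta)=\dim\ker\nabla-\dim\operatorname{coker}\nabla$.

*Proof.* By Serre duality and Lemma 2.1, $h^1(\Theta)=h^2(\Theta)-\chi(\Theta)=h^0(\Omega(K))-h^0(2K+D)$. ∎

This gives a rigidity criterion that depends only on the weighted graph of $D$.

**Corollary 4.2.** *Let $S$ be a smooth ℤ-homology plane of log general type. If $\bigcup_{k_i<0}D_i$ has $r$ connected components, then $h^1(\Theta)\le r-1$.*

*Proof.* Here $\operatorname{Pic}S=0$, so $m=1$. Every $\eta\in\ker\nabla$ has the form $df\otimes\omega$ with $f$ regular on $S$.

Expand $f$ in powers of a local equation of $D_i$. If $k_i\geq0$, we find that $f$ has a pole of order at most $k_i$. If $k_i<0$, then $f-c_i$ vanishes to order at least $-k_i$ for some constant $c_i$. These constants agree on adjacent components. If they all equal $c$, then $(f-c)\omega\in H^0(K)=0$. Hence $\dim\ker\nabla\le r-1$. ∎

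## 5. Proof of Theorem B

Let $d=\deg C$; then $d\geq4$. Let $\pi:X\to\mathbb P^2$ be the minimal log resolution of $C$. Put $D=\pi^{-1}(C)_{\rm red}$, and let $E$ be the strict transform of $C$. The divisor $D-E$ is negative definite, and each of its components has at most three neighbours in $D$.

The pair $(X,D)$ is minimal unless $E^2=-1$ and $C$ has at most two cusps. With one cusp, contracting $E$ would give a $0$-curve with two neighbours. This would give a $\mathbb C^*$-fibration of $S$, which is impossible. With two cusps, $X$ is the blow-up of the minimal completion at a common point of two branching components. Then $\Theta$ and $K+D$ are pull-backs and the twigs are unchanged. So (P3), Lemma 2.1 and Proposition 4.1 hold for $(X,D)$ in all cases.

We have
$$\Delta=K_{X/\mathbb P^2}-\tfrac3d\,\pi^*C,$$
and the coefficient of $E$ in $\Delta$ is $-3/d\in(-1,0)$. **Suppose that $h^1(\Theta)>0$.**

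### Step 1. Reduction to holomorphic forms on a cyclic cover

Write $\lceil\Delta\rceil=B-B'$, where $B$ and $B'$ are effective and have no common component. Both are $\pi$-exceptional.

Local vanishing [La, 9.4.1] gives $R^1\pi_*\mathcal O(B-B')=0$. We also have $H^1(\mathcal O_{B'})=0$, and the map $\mathcal O_{B'}\to\mathcal O_{B'}(B)$ has cokernel of finite length. So $H^1(\mathcal O_{B'}(B))=0$. It follows that $R^1\pi_*\mathcal O(B)=0$, and hence $H^1(X,B)=0$. By Serre duality,
$$H^0(K-B)=H^1(K-B)=0.\tag{5.1}$$

Twisting a line bundle with an integrable logarithmic connection by $-D_i$ does not change its de Rham complex up to quasi-isomorphism, provided the residue along $D_i$ is nonzero [EV, 2.9–2.10]. In passing from $K$ to $K-B$ we meet only the residues $j-k_i$ with $0\le j<k_i$, and these are nonzero. So the logarithmic de Rham complexes of $K-B$ and $K$ have the same $\mathbb H^1$.

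By (5.1) and the vanishing $H^0(K)=H^1(K)=0$, in both cases $\mathbb H^1$ is the space of closed global $1$-forms. Therefore
$$\dim\ker\nabla\le\dim V,\qquad\text{where }V:=H^0(\Omega(K-B)).$$

Let $\tilde S\to S$ be the étale cyclic cover on which $\omega$ becomes single-valued. Extend it to an equivariant morphism $\rho:\tilde X\to X$ from an snc completion of $\tilde S$. Put
$$L=K-\lceil\Delta\rceil,\qquad\bar L=\lfloor\Delta\rfloor-K.$$
Division by $\omega$ identifies $\mathcal O(L)$ with an eigensheaf of $\rho_*\mathcal O_{\tilde X}$. Multiplication by $\omega$ identifies $\mathcal O(\bar L)$ with the eigensheaf of the conjugate character. Note that $K-B\le L$.

Sections of $2K+D-B$ thus become logarithmic $2$-forms on $\tilde X$. A nonzero logarithmic form is not exact on $\tilde S$ [De]. So $H^0(2K+D-B)$ injects into $\operatorname{coker}\nabla$, and Proposition 4.1 gives
$$h^0(2K+D-B)<\dim V.\tag{5.2}$$

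Elements of $V$ become logarithmic $1$-forms on $\tilde X$. They have no poles along the curves dominating $E$, because the coefficient of $E$ in $\Delta$ is not an integer. The other boundary curves are contracted by $\pi\circ\rho$, so their classes are linearly independent. The residues of a logarithmic $1$-form give a linear relation among these classes, so they all vanish.

Thus $V$ consists of holomorphic $1$-forms on $\tilde X$, lying in one eigenspace. Complex conjugation gives
$$\dim V\le h^1(\bar L).\tag{5.3}$$

### Step 2. The zero divisor of a form

Let $0\ne\alpha\in V$, and let $Z$ be the divisorial part of its zero scheme. Put
$$M=Z+B-K,\qquad\Lambda=Z+B-\Delta.$$
Then $\Lambda\equiv M$ and $\Lambda\geq0$. The support of $\Lambda$ contains every $D_i$ with $k_i\notin\mathbb Z$, in particular $E$.

Locally on $\tilde X$, the form $\alpha$ is a logarithmic form multiplied by a function with divisor $\rho^*\Lambda$. Hence
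$$\alpha\text{ pulls back to zero on every curve in }\rho^{-1}(\operatorname{Supp}\Lambda).\tag{5.4}$$

The section $\alpha$ gives an exact sequence
$$0\to\mathcal O(M)\to\Omega\to\mathcal I_W(K+D-M)\to0,\tag{5.5}$$
where $W$ is a finite scheme. By [De], $H^1(\Omega)$ is a subquotient of $H^2(S,\mathbb C)=0$. Since $K+D-M=2K+D-B-Z$, we get $h^1(M)\le h^0(2K+D-B)$. By (5.2),
$$h^1(M)<\dim V.\tag{5.6}$$

**Claim.** *The support of $\Lambda$ is not negative definite.*

Suppose it is, and let $Y$ be an integral divisor with $0<Y\le\lceil\Lambda\rceil$. Then
$$\bar L+Y\equiv Y-\{\Delta\}=Y'-Y'',$$
where $Y'$ and $Y''$ are effective without common components, and $Y'$ has the same support as $Y$. Some component $Y_0$ of $Y$ satisfies $Y'\cdot Y_0<0$, and so $(\bar L+Y)\cdot Y_0<0$. Therefore $H^1(\bar L+Y-Y_0)$ injects into $H^1(\bar L+Y)$.

By induction, $H^1(\bar L)$ injects into $H^1(\bar L+\lceil\Lambda\rceil)=H^1(M)$. This contradicts (5.3) and (5.6), and proves the claim.

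### Step 3. A fibration

By the claim, $\operatorname{Supp}\Lambda$ carries a nonzero effective divisor of nonnegative square. Let $G\neq0$ be the nef part of its Zariski decomposition.

Let $A$ be the quotient of $\operatorname{Alb}\tilde X$ by the abelian subvariety generated by the Jacobians of the components of $\rho^*G$. By (5.4), $\alpha$ is pulled back from $A$. So the map $\tilde X\to A$ is nonconstant, and it contracts every component of $\rho^*G$.

By the Hodge index theorem, the image of this map is a curve, and $\rho^*G$ is a positive rational combination of fibres of its Stein factorization. So $\rho^*G$ is semiample, and therefore so is $G$. It defines a morphism $g:X\to\mathbb P^1$ with connected fibres.

The form $\alpha$ vanishes on the fibres of $g$, and it is nonzero on every horizontal curve. By (5.4), $\Lambda$ is vertical.

Such a fibration exists for every nonzero element of $V$. There are only countably many fibrations on $X$, and $V$ is not a countable union of proper subspaces. So a single $g$ works for all of $V$.

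Let $H$ be a horizontal component of $D$; one exists because $S$ is affine. Since $H\not\subset\operatorname{Supp}\Lambda$, we have $H\neq E$, and the coefficient $k_H$ of $H$ in $\Delta$ is a nonnegative integer.

A curve in $\tilde X$ dominating $H$ is a cyclic cover of $H\cong\mathbb P^1$. It is branched only where $H$ meets components with $k_i\notin\mathbb Z$. It carries a nonzero holomorphic form, so there are at least three branch points. Thus $H$ has exactly three neighbours, and all of them have $k_i\notin\mathbb Z$. In particular, they lie in $\operatorname{Supp}\Lambda$ and are vertical.

It follows that $L\cdot H\le-1$ and $M\cdot H=\Lambda\cdot H>0$. The logarithmic cotangent bundle of $H$ is $\mathcal O_H(1)$. Restriction to $H$ embeds $V$ in $H^0(\mathcal O_H(1)\otimes\mathcal O(L))$, and it gives a nonzero map $\mathcal O(M)|_H\to\mathcal O_H(1)$. Together with (5.6), this yields
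$$\dim V=1,\qquad H^1(M)=0,\qquad M\cdot H=1.\tag{5.7}$$

### Step 4. There is only one horizontal component

Let $F$ be a general fibre, and put $F_c=g^*(c)$. Let $\Gamma_c$ be the reduced sum of the components of $F_c$ not contained in $D$. The sheaf $\mathcal O(M)$ is the saturation of $g^*\Omega^1_{\mathbb P^1}$ in $\Omega$, so
$$M\sim-2F+\sum_c(F_c-\Gamma_c).\tag{5.8}$$
In particular, $M\cdot D_i=-\Gamma_c\cdot D_i\le0$ for $D_i\subset F_c$.

By (5.8), $g_*\mathcal O(M)=\mathcal O(\nu-2)$, where $\nu$ is the number of fibres contained in $D$. Since $H^1(M)=0$, we have $\nu\geq1$. Every such fibre contains $E$, because $D-E$ is negative definite. So $\nu=1$; call this fibre $F_\infty$.

It follows that $h^0(M)=0$. Also $h^2(M)=h^0(K-M)=0$, because $M\equiv\Lambda\geq0$ and $X$ is rational. Hence $\chi(M)=0$, that is,
$$M\cdot(K-M)=2.\tag{5.9}$$

The divisor $\Lambda$ is vertical and numerically equivalent to (5.8). By Zariski's lemma,
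$$\Lambda=\sum_c(a_cF_c-\Gamma_c),\qquad\sum_c(1-a_c)=2,\qquad a_\infty>0.\tag{5.10}$$
In particular, $M\cdot P\geq a_\infty F\cdot P>0$.

All twigs are vertical, since the horizontal components are branching. For each twig component $U_j$ put $s_j=-M\cdot U_j\in\mathbb Z_{\geq0}$, and let $J=\sum s_jU_j^*$. The class $M-J$ is vertical and orthogonal to all twig components. Using (2.1), we get
$$M\cdot N-M^2\geq J\cdot N-J^2\geq\sum_js_j\bigl(U_j^*\cdot N-(U_j^*)^2\bigr)\geq0.$$
Therefore $M\cdot(K+D-M)=M\cdot P+M\cdot N-M^2>0$. On the other hand, (5.5) gives
$$1=c_2(\Omega)=\operatorname{length}W+M\cdot(K+D-M).$$
So $W=\emptyset$, and (5.9) gives $M\cdot D=-1$.

Suppose $D$ has $h$ horizontal components. They are pairwise disjoint and each has three neighbours. So the vertical part of $D$ has $2h+1$ connected components. One is the support of $F_\infty$, and each of the others meets some $\Gamma_c$. By (5.7) and (5.8),
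$$-1=M\cdot D\le h-2h.$$
Hence $h=1$, and equality holds.

We conclude that $D-H$ has three connected components: the support of $F_\infty$ and two others, $T$ and $R$. Each of $T$ and $R$ has intersection number exactly $1$ with the curve $\Gamma_c$ of its fibre.

### Step 5. Multiple fibres

The vertical components of $D$ now span $F^\perp$. By Zariski's lemma, $\Gamma_c$ is irreducible for every $c\neq\infty$. Since $W=\emptyset$, the curve $\Gamma_c\cap S$ is smooth. Let $m_c$ be the multiplicity of $\Gamma_c$ in $F_c$, and put
$$x=-e(F\cap S)=(K+D)\cdot F\geq1,\qquad x_c=-e(\Gamma_c\cap S).$$

By (P2), $x_c\geq0$. Apply (P4) to the étale cover of $S$ obtained by adjoining $(g-c)^{1/m_c}$. This gives $m_cx_c\le x$. Additivity of the Euler characteristic gives
$$\sum_{c\neq\infty}(x-x_c)=x+1.\tag{5.11}$$

The units on $S$ are constant, and $\mathbb C(g)$ is algebraically closed in $\mathbb C(X)$. So the curves $\Gamma_c$ generate a subgroup $\bigoplus\mathbb Z/m_c$ of $\operatorname{Pic}S=\mathbb Z/d$. In particular, the $m_c$ are pairwise coprime. This subgroup contains $K|_S=(Z-M)|_S$, since $Z$ is vertical. Hence
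$$d\ \text{ divides }\ 3\prod m_c.\tag{5.12}$$

The coefficient $a_cm_c-1$ of $\Gamma_c$ in $\Lambda$ is nonnegative. So (5.10) gives $\sum_{c\ne\infty}(1-1/m_c)>1$, and at least two of the $m_c$ exceed $1$.

If three of them did, (5.11) would give $x+1\geq(\frac12+\frac23+\frac45)x$, so $x=1$. But each of the three contributes at least $1$ to (5.11), a contradiction.

So exactly two exceed $1$, say $m_0=p<m_1=q$. By (5.11),
$$x-\lfloor x/p\rfloor-\lfloor x/q\rfloor\le1.$$
If $(p,q)\neq(2,3)$, then $1-\frac1p-\frac1q\geq\frac3{10}$, so $x\le3$. The value $x=3$ is impossible, because $q\geq4$. Therefore
$$\text{either}\quad(p,q)=(2,3)\text{ and }x\le6,\qquad\text{or}\quad x\le2.$$

### Step 6. Both cases are impossible

The components of $F_\infty$ other than $E$ are the exceptional curves created after $H$ over its cusp, together with those over the other cusps. Contract them to get a smooth surface $X_1$.

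The exceptional divisor of $X_1\to\mathbb P^2$ is $T+H+R$, and $H^2=-1$ on $X_1$. The fibration descends to $X_1$. Its fibre at infinity is supported on the strict transform $C_1$ of $C$. Put $\delta=F\cdot H$.

**Case $(p,q)=(2,3)$, $x\le6$.** Take a curve germ meeting $H$ transversally at a general point, and let $\xi$ be its image in $\mathbb P^2$. Let $\Xi$ be the exceptional part of the total transform of $\xi$ on $X_1$.

The link of $\xi$ is an $(a,b)$-cable of the link of a possibly smooth branch, with $a,b$ coprime and $2\le a<b$. The Milnor number $\mu'$ of that branch is even. The standard formulas for plane branches [EN] give
$$\Xi^2=-ab,\qquad K_{X_1}\cdot\Xi=\mu(\xi)-ab,\qquad\mu(\xi)=(a-1)(b-1)+a\mu'.$$

The curve $C_1$ is disjoint from $T+R$. So $C_1\sim d\ell-n\Xi$, where $\ell$ is the class of a line and $n=C_1\cdot H$. From $C_1^2=0$ we get $d^2=n^2ab$. Thus $a=u^2$, $b=v^2$ and $d=nuv$. It follows that $F\equiv\delta(uv\ell-\Xi)$, and
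$$x=(K_{X_1}+H)\cdot F=\delta\,(u^2+v^2-3uv-u^2\mu').$$

By (5.12), $uv$ divides $18$. So $(u,v)$ is $(2,3)$ or $(2,9)$. In the first case $x<0$. In the second, $x/\delta=31-4\mu'\equiv7\pmod8$. Both contradict $1\le x\le6$.

**Case $x\le2$.** We have $x=\delta(k_H+1)$, where $k_H\geq0$ and $K\cdot F=\delta k_H$ is even. So $k_H=0$, $\delta=x$, and $F$ is elliptic.

Since $q\geq3$, we have $x_1=0$, so $\Gamma_1\cap S\cong\mathbb C^*$. Since $q>\delta$, the curve $\Gamma_1$ is disjoint from $H$. By Step 4 it therefore meets both $T$ and $R$. So $T$ and $R$ lie in $F_1$.

Then $F_0=p\Gamma_0$, which forces $p=\delta=2$. Now (5.11) gives $x_0=1$, and $x_c=2$ for $c\neq0,1,\infty$. So $\Gamma_0$ and all these fibres $F_c$ are smooth elliptic curves.

The fibre of $X_1$ at infinity is an irreducible cuspidal curve, so it has Kodaira type $II$. The monodromy around $0$ is trivial. Hence the monodromy around $1$ has order $6$. In the relatively minimal model $X_0$ of $X_1$, the fibre over $1$ is therefore of type $II$ or $II^*$. Either type has exactly one component of multiplicity one.

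The surface $X_0$ is a rational elliptic surface with a double fibre, so $K_{X_0}\equiv-\frac12F$. The image of $H$ thus has canonical degree $-1=K_{X_1}\cdot H$. Hence $X_1\to X_0$ is an isomorphism near $H$. So the two neighbours of $H$ in $T$ and $R$ survive on $X_0$. Both have multiplicity one, because $\delta=2$. This is a contradiction.

We have proved that $H^1(\Theta)=0$.

### The consequences

Stratify the rational cuspidal curves of degree $d$ into finitely many smooth irreducible families, defined over $\overline{\mathbb Q}$, that admit simultaneous log resolutions.

Let $C$ be as in the theorem. Since $H^1(\Theta)=0$, every deformation of $(X,D)$ is locally trivial. A trivialization respects the components of $D$, so it descends to $\mathbb P^2$. Thus $C$ is projectively rigid, and the curves projectively equivalent to $C$ contain a dense open subset of its stratum. Each stratum has at most one such equivalence class, and that class contains a $\overline{\mathbb Q}$-point. ∎

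## 6. Proof of Theorem C

Let $S$ be a ℚ-homology plane whose smooth locus $S_0$ is of log general type. Let $(X,D)$ be an snc completion of $S_0$.

We use log birational boundedness, which goes back to Alexeev [Al]; see [HMX1, Theorem 3.1] and [HMX2, Theorem 1.3]. It gives a bounded family of snc pairs $(Z,B)$ with the following property. For every snc surface pair $(X,D)$ with $D$ reduced and $0<\operatorname{vol}(K+D)\le3$, some member admits a birational map $Z\dashrightarrow X$ such that $B$ contains the strict transform of $D$ and every contracted curve. By (P2), this applies to our pair.

Take a smooth common resolution $W$, with morphism $p:W\to Z$. Let $B_W$ be the union of $p^{-1}(B)$ and the exceptional curves of $p$. Let $D_\infty\subset B_W$ be the preimage of the boundary of $S$ at infinity. It is connected and supports a big divisor, so $p$ does not contract it to a point.

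There is a proper birational morphism $\phi:W\setminus D_\infty\to S$. Its fibres are connected, and its exceptional curves lie in $B_W$.

Call a $p$-exceptional curve $A$ *essential* if $A\not\subset D_\infty$ and $\phi$ does not contract it.

**Claim.** *Let $A$ be essential, and put $z=p(A)$. Then $z$ is a node of $B$, and $A$ lies on the chain in $p^{-1}(z)$ joining the two branches of $B$. Both branches and all other curves of this chain lie in $D_\infty$.*

*Proof.* The set $p^{-1}(z)$ is a tree. It meets the rest of $B_W$ in one point for each branch of $B$ at $z$.

Suppose two distinct points of $A$ are connected within the divisor $B_W-A$. Then $z$ must be a node, and $A$ must lie on the chain joining the two branches. The two points must be the points $a_1,a_2$ where $A$ meets its neighbours along that chain.

Since $S$ is affine, $A$ meets $D_\infty$. Suppose it does so in a single point $a$. By (P2), $\phi$ is not injective on $A\setminus\{a\}\cong\mathbb C$. So two points of $A\setminus\{a\}$ are connected by a fibre of $\phi$, and they must be $a_1$ and $a_2$. Then the connected component of $B_W-A$ through $a$ lies in $p^{-1}(z)$. This component contains $D_\infty$, which is impossible.

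So $A$ meets $D_\infty$ in at least two points. Since $D_\infty$ is connected, these points are $a_1$ and $a_2$. From each of them $D_\infty$ must leave $p^{-1}(z)$ without passing through $A$. So it contains the rest of the chain and both branches. ∎

In particular, there is at most one essential curve over each point of $Z$. Let $Z'\to Z$ be the minimal sequence of blow-ups of nodes that extracts all essential curves. Then $p$ factors through $Z'$. Let $D'\subset Z'$ be the image of $D_\infty$. By the claim, $(Z',D')$ is an expansion of $(Z,p(D_\infty))$.

Each curve contracted by $W\to Z'$ either lies in $D_\infty$, or is contracted by $\phi$ and is disjoint from $D_\infty$. So $\phi$ induces a proper birational morphism $Z'\setminus D'\to S$. Its exceptional curves come from components of $B$ disjoint from $p(D_\infty)$.

If $S$ is smooth, these components contract to smooth points. After contracting them on $Z$, we find that $S$ itself is the complement of the boundary in an expansion. Contracting components of $B$ to smooth points and omitting other components preserves boundedness, since both can be done in families after a stratification and a finite base change. This proves the first assertion.

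In all cases $D'$ is an snc boundary of $S$ at infinity. Its components that are exceptional over $Z$ lie in twigs, at most two twigs for each node of $B$. So the number of tips of $D'$ is bounded, and so is the number of its components outside twigs. Contracting a non-branching $(-1)$-curve increases neither number. Hence the minimal boundaries have finitely many core graphs.

Finally, the finite group $G=\operatorname{Aut}S$ acts on a suitable snc completion $(X,D)$ of $S_0$. The divisor $K+D$ is the pull-back of $K_{X/G}+\Phi$, where $(X/G,\Phi)$ is log canonical and the coefficients of $\Phi$ lie in $\{1-\frac1n:n\geq1\}\cup\{1\}$. By [Al], the positive volumes of such pairs are bounded below by some $v_0>0$. Thus $|G|\le3/v_0$. ∎
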